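\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{tw}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{fa}{Fact}
\newtheorem{rem}{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lay}[1]{\langle #1\rangle_\delta}

\begin{document}
\begin{center}
{\Large Compressible Navier--Stokes equations with inflow condition\\[3pt] and general non-monotone pressure}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip6mm
\centerline{\bf Abstract}
\smallskip

We prove that the barotropic compressible Navier--Stokes system in a bounded three dimensional domain has global weak solutions for large data and for every locally Lipschitz pressure growing like $\rho^\gamma$ with $\gamma\ge 9/5$. The pressure may decrease on an unbounded set, and no growth condition is imposed on its derivative. The boundary velocity is arbitrary, so both the no-slip and the inflow--outflow problem are covered. To our knowledge, pressures which are not eventually monotone had been treated only on the torus, for $\gamma>9/5$ and under a polynomial bound on the derivative. The proof follows the two-point oscillation of the density along the flow and shows that the set where it survives in the limit carries no mass.

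\section{Introduction}
We study a viscous barotropic fluid in a bounded domain $\Omega\subset\R^3$, through whose boundary $\Gamma$ it may enter and leave. The density $\rho$ and the velocity $u$ solve
\begin{equation}\label{sys}
\begin{array}{lcl}
\partial_t\rho+\dv(\rho u)=0&\mbox{in}&(0,T)\times\Omega,\\[2pt]
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv\St(\nabla u)+\nabla p(\rho)=0&\mbox{in}&(0,T)\times\Omega,\\[2pt]
u=u_B&\mbox{on}&(0,T)\times\Gamma,\\[2pt]
\rho=\rho_B&\mbox{on}&(0,T)\times\Gamma_{in},\\[2pt]
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0)&\mbox{in}&\Omega .
\end{array}
\end{equation}
Here $\St(\nabla u)=\mu(\nabla u+\nabla u^T)+\lambda\dv u\,\mathbb I$ with $\mu>0$, $\lambda\ge0$. With $n$ the outer normal,
$$
\Gamma_{in}=\{x\in\Gamma:\ u_B\cdot n<0\},\qquad \Gamma_{out}=\{x\in\Gamma:\ u_B\cdot n>0\}.
$$
The no-slip problem is the case $u_B=0$. Our aim is to construct weak solutions for large data without assuming that $p$ is monotone, even for large densities. We first recall the results closest to this question. The general theory can be found in the monographs \cite{F04,Li,NS,PS}.

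Global weak solutions for increasing pressures of growth $\rho^\gamma$ were obtained by Lions \cite{Li} for $\gamma\ge9/5$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. In both works monotonicity gives a sign to the term which drives the oscillations of the density. Feireisl \cite{F02} allowed $p$ to decrease on a bounded interval.

The inflow problem was treated by Novo \cite{No} and Girinon \cite{Gi} under geometric restrictions, and by Plotnikov and Soko{\l}owski \cite{PS}. Chang, Jin and Novotn\'y \cite{CJN} solved it for general domains and boundary velocities; see also \cite{KN}. As in \cite{F02}, the pressure in \cite{CJN} has to be increasing outside a compact set.

Eventual monotonicity was first removed by Bresch and Jabin \cite{BJ}, by means of weighted nonlocal estimates. They work on the torus, and in dimension three they assume
\begin{equation}\label{BJ}
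|p'(z)|\le Cz^{\tilde\gamma-1},\qquad \gamma>\tfrac35\big(\max\{2,\tilde\gamma\}+1\big).
\end{equation}
Their method was extended to pressures depending on $(t,x)$ in \cite{BJW}. For the compressible Stokes system, general pressures were treated in \cite{Sz}. These results are also periodic. We know of no counterpart of the theorem of \cite{BJ} in a domain with boundary, even for $u_B=0$.

In this paper we prove such a theorem for arbitrary $u_B$. We also remove the bound on $p'$ in \eqref{BJ} and reach the endpoint $\gamma=9/5$.

Our argument has some resemblance to the way in which Mucha and Piasecki \cite{MP} estimate the density in a steady inflow problem. They use the effective viscous flux to turn the pressure into a zero order term of a transport equation. They then write this equation at two points and estimate a double integral of $|\rho(x)-\rho(y)|^q$ against a singular kernel. The transport acts only through $u(x)-u(y)$, and the outflow term has the right sign. The inflow term is compared with the boundary datum, with a separate argument where the flow is tangent to $\Gamma$.

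In \cite{MP} the velocity is Lipschitz and the outcome is a fractional Sobolev bound. No such bound is available here. We use a double integral localized around a point, and pass to the limit first along the approximating sequence and then as the distance between the points goes to zero. This leaves a function $V\ge0$ which vanishes initially and on $\Gamma_{in}$, and which formally satisfies
$$
\partial_tV+\dv(Vu)\le C(\rho)\,V .
$$
The coefficient $C(\rho)$ is finite but may grow arbitrarily fast, so Gronwall's lemma says nothing about $\int V$. The main new step is to estimate instead the mass of the set $\{V>0\}$. Below a level $\rho=M$ the coefficient is bounded, and then this set cannot grow along the flow, however large the bound is. The mass crossing the level $M$ is controlled by $\int_{\{\rho\ge M\}}\rho|\dv u|$. This quantity does not involve $p$, and it tends to zero if $\rho\in L^2$. The second new step is an $L^2$ bound on the density up to a boundary with inflow and outflow.

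Several tools are borrowed. The function $V$ is of the type of the defect used by Lions \cite{Li}, and the commutator argument is that of DiPerna and Lions \cite{DL}. The idea of discarding the particles which visit large densities underlies the weights of \cite{BJ}. The renormalization by which we follow the set $\{V>0\}$ is the usual one for the vacuum set, see \cite{NP}.

\subsection{Functional spaces}
We fix $T>0$, put $Q=(0,T)\times\Omega$ and $\nu=2\mu+\lambda$, and abbreviate $L^q(0,T;X(\Omega))$ to $L^qX$. By $C_wL^q$ we denote the weakly continuous functions from $[0,T]$ to $L^q(\Omega)$. A bar over an expression denotes its weak limit in $L^1(Q)$.

Let $K\ge0$ be a smooth even function on $\R^3$ with integral one and support in the unit ball. We set $K_h=h^{-3}K(\cdot/h)$ and $f_h=K_h*f$, the convolution being in $x$ only. We also fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

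We shall need the Bogovskii operator in the following form, see \cite{GHH}.
\begin{fa}\label{F:bog}
There is a linear operator $\B$ with $\dv\B f=f$ whenever $\int_\Omega f=0$, which for every $1<q<\infty$ is bounded
$$
W^{1,q}_0(\Omega)\to W^{2,q}_0(\Omega),\qquad L^q(\Omega)\to W^{1,q}_0(\Omega),\qquad \big(W^{1,q'}(\Omega)\big)^*\to L^q(\Omega).
$$
\end{fa}

\subsection{Problem formulation}
We assume that $p$ is continuous on $[0,\infty)$, that $p(0)=0$, and that for some $a\ge1$
\begin{equation}\tag{A1}
a^{-1}z^\gamma-a\le p(z)\le az^\gamma+a\quad\mbox{for }z\ge0,\qquad\gamma\ge 9/5 .
\end{equation}
Monotonicity is replaced by the following local condition, which holds for every locally Lipschitz function:
\begin{equation}\tag{A2}
\mbox{for each }R>0\mbox{ there is }\Lambda_R\ge0\mbox{ such that }p(z)+\Lambda_Rz\mbox{ is nondecreasing on }[0,R].
\end{equation}
The pressure potential and its infimum are
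$$
H(z)=z\int_1^z\frac{p(s)}{s^2}\,ds,\quad H(0)=0,\qquad \underline H=\inf_{z\ge0}H(z).
$$
The data satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^\gamma(\Omega),\quad\sqrt{\rho_0}\,u_0\in L^2(\Omega),\quad 0\le\rho_B\in L^\gamma(\Gamma),\quad u_B\in C^2(\Gamma).
\end{equation}
We fix an extension $U\in W^{1,\infty}(\Omega)$ of $u_B$ and write $w=u-U$. In Theorem \ref{T1} the extension is the one given by Fact \ref{F:cjn} below. Elsewhere it is arbitrary.

We say that $g$ \emph{is transported by $u$ with source $S$ and data $(g_0,g_B)$} if
\begin{equation}\label{tr}
\int_Q\big[g(\partial_t\varphi+u\cdot\nabla\varphi)+S\varphi\big]=-\int_\Omega g_0\varphi(0)+\int_0^T\!\!\int_{\Gamma_{in}}g_B\,u_B\cdot n\,\varphi
\end{equation}
for all $\varphi\in C_c^1([0,T)\times(\Omega\cup\Gamma_{in}))$. If $g$, $gu$ and $S$ are integrable, Lipschitz functions with such support are admissible as well. The notion of solution is that of \cite{CJN}.

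\begin{df}\label{D}
A weak solution of \eqref{sys} is a pair with $0\le\rho\in L^\infty L^\gamma$, $w\in L^2W^{1,2}_0$ and $\rho|u|^2\in L^\infty L^1$, which has the following properties.

(i) For $b(z)=z$, and for every $b\in C^1([0,\infty))$ with compactly supported derivative, $b(\rho)$ is transported by $u$ with source $(b(\rho)-\rho b'(\rho))\dv u$ and data $(b(\rho_0),b(\rho_B))$.

(ii) For all $\varphi\in C_c^1([0,T)\times\Omega;\R^3)$,
\begin{equation}\label{mom}
\int_Q\big[\rho u\cdot\partial_t\varphi+\rho u\otimes u:\nabla\varphi+p(\rho)\dv\varphi-\St(\nabla u):\nabla\varphi\big]=-\int_\Omega\rho_0u_0\cdot\varphi(0).
\end{equation}

(iii) Let $E=\int_\Omega(\frac12\rho|w|^2+H(\rho))$, and let $E_0$ be the same expression for the initial data. For a.e.\ $\tau\in(0,T)$,
\begin{multline}\label{en}
E(\tau)+\int_0^\tau\!\!\int_\Omega\St(\nabla u):\nabla w\le E_0-\int_0^\tau\!\!\int_\Omega\big[p(\rho)\dv U+\rho\,(u\cdot\nabla U)\cdot w\big]\\
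-\tau\int_{\Gamma_{in}}H(\rho_B)\,u_B\cdot n-\tau\underline H\int_{\Gamma_{out}}u_B\cdot n .
\end{multline}
\end{df}

Property (i) extends to $b(z)=\sqrt z$, $\sqrt{1+z}$ and $(1+z)^{1/5}$. To see this, apply it to $b(z+1/j)\chi(z/j)$ and let $j\to\infty$ by dominated convergence.

\subsection{The domain}
We assume only that $\Omega$ is bounded and of class $C^2$. Nothing is required of the set where the flow is tangent to $\Gamma$. The function $d={\rm dist}(\cdot,\Gamma)$ is of class $C^2$ on $\{x\in\overline\Omega:\ d\le2\delta_0\}$ for some $\delta_0>0$. Let $\zeta$ be a Lipschitz function on $\overline\Omega$ equal to $U\cdot\nabla d$ on $\{d\le\delta_0\}$. Thus $\zeta=-u_B\cdot n$ on $\Gamma$. For $0<\delta\le\delta_0$ we put
$$
\eta_\delta=\min\{(2d/\delta-1)_+,1\},\qquad A_\delta=\{x\in\Omega:\ \delta/2<d<\delta\},\qquad\lay f=\frac2\delta\int_{A_\delta}f\,dx .
$$
If $f$ is continuous on $\overline\Omega$, then $\lay f\to\int_\Gamma f$ as $\delta\to0$. Since $\nabla\eta_\delta=\frac2\delta1_{A_\delta}\nabla d$, we have
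\begin{equation}\label{layer}
\int_\Omega f\,u\cdot\nabla\eta_\delta=\lay{f\zeta}+\int_\Omega f\,w\cdot\nabla\eta_\delta,\qquad|w\cdot\nabla\eta_\delta|\le2\,\frac{|w|}d\,1_{A_\delta}.
\end{equation}
Hardy's inequality gives $\|w/d\|_{L^2}\le C\|\nabla w\|_{L^2}$. Consequently
\begin{equation}\label{hardy}
\int_Q|f|\,|w\cdot\nabla\eta_\delta|\le C\|f\|_{L^2((0,T)\times A_\delta)}\|\nabla w\|_{L^2(Q)},
\end{equation}
which tends to zero with $\delta$ if $f\in L^2(Q)$. Finally, the trace theorem on the surfaces $\{d=s\}$ holds uniformly in $s\le\delta_0$, and so
\begin{equation}\label{trace}
\lay{|\phi|^{12/7}}^{7/12}\le C\|\phi\|_{W^{1,18/13}(\Omega)} .
\end{equation}

\subsection{Main result}
\begin{tw}\label{T1}
Let $\Omega\subset\R^3$ be a bounded $C^2$ domain. Let $p$ satisfy (A1) and (A2), and let the data satisfy \eqref{data}. Then for every $T>0$ problem \eqref{sys} has a weak solution, and $\rho\in L^{\gamma+1/5}(Q)$.
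\end{tw}
We deduce this from a stability result.
\begin{tw}\label{T2}
Let $\Omega$, $p$ and the data be as in Theorem \ref{T1}. Let $p_k$ be continuous functions with $p_k(0)=0$ which satisfy (A1) with common constants and converge to $p$ locally uniformly on $[0,\infty)$. Let $(\rho_k,u_k)$ be weak solutions with pressure $p_k$, boundary velocity $u_B$, and data such that
$$
\rho_{0,k}\to\rho_0\mbox{ in }L^\gamma(\Omega),\quad\sqrt{\rho_{0,k}}\,u_{0,k}\to\sqrt{\rho_0}\,u_0\mbox{ in }L^2(\Omega),\quad\rho_{B,k}\to\rho_B\mbox{ in }L^\gamma(\Gamma).
$$
Then, along a subsequence, $\rho_k\to\rho$ strongly in $L^\gamma(Q)$ and $u_k\rightharpoonup u$ in $L^2W^{1,2}$. The limit is a weak solution of \eqref{sys} with $\rho\in L^{\gamma+1/5}(Q)$.
\end{tw}

\begin{rem}
Every three dimensional pressure admitted by \eqref{BJ} satisfies our assumptions. The law $p(z)=z^2(2+\sin z)$ is covered by Theorem \ref{T1}, but it is not eventually monotone and it violates \eqref{BJ}. The same is true of $p(z)=z^{9/5}(2+\sin e^z)$.
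\end{rem}
\begin{rem}
The condition $\lambda\ge0$ serves only to quote Fact \ref{F:cjn}. The proof of Theorem \ref{T2} needs just $\mu>0$ and $\nu>0$.
\end{rem}

Section 2 contains the estimates. After the energy bound we treat the transport equation in Section 2.2, which is the core of the argument. Sections 2.3 and 2.4 verify its two hypotheses: square integrability of the density and a one-sided bound on the pressure term. The theorems are proved in Section 3, and Section 4 discusses what remains open.

\section{Approximation and a priori bounds}
The approximate solutions are supplied by a special case of the existence theorem of \cite{CJN}.
\begin{fa}\label{F:cjn}
Let $\Omega$ be a bounded $C^2$ domain and $u_B\in C^2(\Gamma)$. There is an extension $U\in W^{1,\infty}(\Omega)$ of $u_B$ with the following property. Let $\gamma>3/2$ and let $p\in C^\infty([0,\infty))$ satisfy $p(0)=0$, $p'(0)>0$ and $p(z)=z^\gamma$ for large $z$. Let the data satisfy \eqref{data}, with $\int_\Omega\rho_0>0$ and with $\rho_B$ continuous and positive. Then \eqref{sys} has a weak solution in the sense of Definition \ref{D}.
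\end{fa}
The theorem in \cite{CJN} applies to pressures $p_1-p_2$, where $p_1$ has positive derivative and growth $\gamma$, and $p_2\ge0$ is smooth and compactly supported. Every $p$ in Fact \ref{F:cjn} has this form, with $p_2$ vanishing near zero.

From now on $(\rho_k,u_k)$ is a sequence as in Theorem \ref{T2}, $w_k=u_k-U$, and $H_k$ is the potential of $p_k$. Constants $C$ do not depend on $k$.

\subsection{Energy estimate}
\begin{lem}\label{L:en}
We have
\begin{equation}\label{bounds}
\|\rho_k\|_{L^\infty L^\gamma}+\big\|\rho_k|u_k|^2\big\|_{L^\infty L^1}+\|u_k\|_{L^2W^{1,2}}\le C .
\end{equation}
\end{lem}
\begin{proof}
By (A1), there is $c>0$ such that
\begin{equation}\label{Hk}
cz^\gamma-C\le H_k(z)\le Cz^\gamma+C .
\end{equation}
Hence the initial and boundary terms in \eqref{en} are bounded. Since $w_k$ vanishes on $\Gamma$,
$$
\int_\Omega\St(\nabla u_k):\nabla w_k\ge c\|\nabla w_k\|_{L^2}^2-C .
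$$
The remaining integrand in \eqref{en} is bounded in absolute value by $C(1+\rho_k^\gamma+\rho_k|w_k|^2)$. Gronwall's lemma and the Poincar\'e inequality give \eqref{bounds}.
\end{proof}

\subsection{Transport equation}
We measure the oscillation of a density $f$ near a point $x$ by
\begin{equation}\label{twopoint}
\mathcal V_h[f](x)=\frac12\iint K_h(x-y)K_h(x-y')\,\big|\sqrt{f(y)}-\sqrt{f(y')}\big|^2dy\,dy'=f_h(x)-\big((\sqrt f)_h(x)\big)^2 .
\end{equation}
Suppose that $\rho_k\to\rho$ and $\sqrt{\rho_k}\to r$ in $C_wL^1$. Then $\mathcal V_h[\rho_k]$ converges to $V_h:=\rho_h-r_h^2$ as $k\to\infty$, and $V_h$ converges to
$$
V:=\rho-r^2
$$
as $h\to0$. (Thus $V_h$ is not the mollification of $V$.) The sequence $\rho_k$ converges strongly exactly when $V=0$. The following proposition gives a criterion for this, in which the momentum equation plays no part.

\begin{prop}\label{P}
Let $u-U\in L^2W^{1,2}_0$, $\rho\in L^\infty L^\gamma\cap L^2(Q)$, $0\le r\le\sqrt\rho$ and $m\in L^1(Q)$. Assume that
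\begin{itemize}
\item[(a)] $\rho$ is transported by $u$ with source $0$ and data $(\rho_0,\rho_B)$;
\item[(b)] $r$ is transported by $u$ with source $m/2$ and data $(\sqrt{\rho_0},\sqrt{\rho_B})$;
\item[(c)] there is a nondecreasing function $L:[0,\infty)\to[0,\infty)$ such that
$$
m-r\dv u\ge-L(r)\,V\quad\mbox{a.e.\ in }Q .
$$
\end{itemize}
Then $V=0$ a.e.\ in $Q$.
\end{prop}
No growth condition is imposed on $L$. We split the proof into an interior computation and two lemmas on the data. For $M\ge1$ and $\ep>0$ let
$$
\Theta(z)=z\chi(z/M),\qquad\beta(z)=\frac z{z+\ep},\qquad\Phi=\Theta(\rho)\,\beta(V).
$$
Since $V\ge0$, we have
\begin{equation}\label{Phi}
0\le\Phi\le2M\min\{1,V/\ep\}.
\end{equation}

\begin{lem}\label{L:int}
Under the assumptions of Proposition \ref{P}, $\partial_t\Phi+\dv(\Phi u)\le R$ in $\mathcal D'(Q)$, where
\begin{equation}\label{R}
R=C_\chi\,1_{\{\rho\ge M\}}\,\rho\,|\dv u|+2M\frac{\ep V}{(V+\ep)^2}\Big(|\dv u|+\sqrt{2M}\,L(\sqrt{2M})\Big)
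\end{equation}
and $C_\chi$ depends only on $\chi$.
\end{lem}
\begin{proof}
Let $(g,S)$ stand for $(\rho,0)$ or $(r,m/2)$, and let $D=\partial_t+u\cdot\nabla$. We write the equation for $g$ at the point $y$, multiply it by $K_h(x-y)$ and integrate in $y$. Since $\nabla_yK_h(x-y)=-\nabla_xK_h(x-y)$, we get for $d(x)>h$
\begin{equation}\label{comm}
Dg_h(x)=S_h(x)+\int g(y)\,\big(u(x)-u(y)\big)\cdot\nabla K_h(x-y)\,dy .
\end{equation}
Let $\Omega'\Subset\Omega$. For small $z$ we have $\|u-u(\cdot-z)\|_{L^2(\Omega')}\le|z|\,\|\nabla u\|_{L^2(\Omega)}$, and $\int|z||\nabla K_h(z)|\,dz\le C$. So the last term of \eqref{comm} is bounded in $L^1((0,T)\times\Omega')$ by $C\|g\|_{L^2(Q)}\|\nabla u\|_{L^2(Q)}$.

Suppose for a moment that $g$ is smooth. Replacing $g(y)$ by $g(x)$ in this term causes an error $O(h)$ in $L^1$ and produces $-g\,(\dv u)_h$. By density, the term therefore converges to $-g\dv u$ for every $g\in L^2(Q)$. We conclude that
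\begin{equation}\label{Dh}
D\rho_h\to-\rho\dv u,\qquad Dr_h\to\tfrac12m-r\dv u\qquad\mbox{in }L^1_{loc}(Q).
\end{equation}

The functions $\rho_h$ and $r_h$ belong to $W^{1,1}_{loc}$, and $V_h\ge0$ by Jensen's inequality. By the chain rule,
$$
D\big[\Theta(\rho_h)\beta(V_h)\big]=\Theta'(\rho_h)\beta(V_h)\,D\rho_h+\Theta(\rho_h)\beta'(V_h)\,\big(D\rho_h-2r_hDr_h\big).
$$
Wherever $\Theta(\rho_h)$ or $\Theta'(\rho_h)$ is nonzero we have $r_h^2\le\rho_h\le2M$. Hence the coefficients of $D\rho_h$ and $Dr_h$ are bounded uniformly in $h$, and they converge a.e. Using \eqref{Dh} and the identity $Df=\partial_tf+\dv(fu)-f\dv u$, we obtain
$$
\partial_t\Phi+\dv(\Phi u)=\big(\Theta(\rho)-\rho\Theta'(\rho)\big)\beta(V)\dv u-\Theta(\rho)\beta'(V)\big[V\dv u+r(m-r\dv u)\big].
$$
In the first term, $|\Theta(z)-z\Theta'(z)|=z^2|\chi'(z/M)|/M\le C_\chi z1_{\{z\ge M\}}$. In the second we use (c), the bound $r\le\sqrt{2M}$ on $\{\Theta(\rho)\ne0\}$, and the identity $V\beta'(V)=\ep V/(V+\ep)^2$. This gives \eqref{R}.
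\end{proof}

To treat the initial and boundary terms we compare the density with the datum. The tool is the inequality
\begin{equation}\label{cmp}
V\le V+(r-\vartheta)^2=\rho-2r\vartheta+\vartheta^2,
\end{equation}
valid for any function $\vartheta$. Its right hand side is affine in $(\rho,r)$, so weak traces suffice to evaluate it.

\begin{lem}\label{L:init}
We have ${\rm ess\,lim}_{t\to0}\int_\Omega V(t)=0$.
\end{lem}
\begin{proof}
The functions $\rho$ and $r$ belong to $L^\infty L^\gamma$ and $L^\infty L^2$ respectively. By \eqref{tr}, as $t\to0$ outside a null set, $\rho(t)\rightharpoonup\rho_0$ in $L^\gamma$ and $r(t)\rightharpoonup\sqrt{\rho_0}$ in $L^2$. Integrate \eqref{cmp} over $\Omega$ with $\vartheta=\sqrt{\rho_0}$.
\end{proof}

\begin{lem}\label{L:bd}
For every $0\le\psi\in C^1_c(0,T)$,
$$
\limsup_{\delta\to0}\int_Q\psi\,\Phi\,u\cdot\nabla\eta_\delta\le0 .
$$
\end{lem}
\begin{proof}
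In this proof the constants may depend on $M$, $\ep$ and $\psi$. By \eqref{layer} and \eqref{hardy} it suffices to consider $\int_0^T\psi\lay{\Phi\zeta}\,dt$.

Fix $\kappa>0$ and let $\phi=(\zeta-\kappa)_+$. This is a Lipschitz function with compact support in $\Omega\cup\Gamma_{in}$. We have $\zeta\phi\ge0$ and $\zeta\le2\kappa+\zeta\phi/\kappa$. Therefore \eqref{Phi} yields
\begin{equation}\label{split}
\int_0^T\psi\lay{\Phi\zeta}\,dt\le C\kappa+\frac C\kappa\int_0^T\psi\lay{V\zeta\phi}\,dt .
\end{equation}
The term $C\kappa$ accounts for the outflow part and for a neighbourhood of the points of tangency.

Let $(g,g_B)$ be $(\rho,\rho_B)$ or $(r,\sqrt{\rho_B})$, and let $f$ be Lipschitz with compact support in $\Omega\cup\Gamma_{in}$. We take $\varphi=\psi f(1-\eta_\delta)$ in \eqref{tr}. The integrals over $Q$ in which $\eta_\delta$ is not differentiated tend to zero. In the remaining one we apply \eqref{layer} and \eqref{hardy}, using $g\in L^2(Q)$. As $\zeta=-u_B\cdot n$ on $\Gamma$, we find
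$$
\lim_{\delta\to0}\int_0^T\psi\lay{gf\zeta}\,dt=\int_0^T\!\!\int_\Gamma\psi\,g_Bf\zeta .
$$
Now let $\vartheta$ be Lipschitz on $\overline\Omega$. We use this limit with $(g,f)=(\rho,\phi)$ and with $(g,f)=(r,\vartheta\phi)$. Together with \eqref{cmp} and the continuity of $\vartheta^2\zeta\phi$, it gives
$$
\limsup_{\delta\to0}\int_0^T\psi\lay{V\zeta\phi}\,dt\le\int_0^T\!\!\int_\Gamma\psi\,\big(\sqrt{\rho_B}-\vartheta\big)^2\zeta\phi .
$$
The right hand side can be made arbitrarily small, because Lipschitz functions are dense in $L^2(\Gamma)$. So the last term of \eqref{split} tends to zero with $\delta$. It remains to let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
We test the inequality of Lemma \ref{L:int} with $\psi\eta_\delta$ and let $\delta\to0$. By Lemma \ref{L:bd},
$$
\frac d{dt}\int_\Omega\Phi\le\int_\Omega R\qquad\mbox{in }\mathcal D'(0,T).
$$
By \eqref{Phi} and Lemma \ref{L:init}, $\int_\Omega\Phi(t)$ tends essentially to zero as $t\to0$. Hence
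$$
\int_Q\Phi\le T\int_QR .
$$
We first let $\ep\to0$ with $M$ fixed. The factor $\ep V/(V+\ep)^2$ is bounded by $1/4$ and tends to zero at every point. So the second term of \eqref{R}, the only one containing $L$, tends to zero in $L^1(Q)$. Since $\beta(V)\to1_{\{V>0\}}$, we obtain
\begin{equation}\label{mass}
\int_{Q\cap\{V>0\}}\rho\,\chi(\rho/M)\le C_\chi T\int_{Q\cap\{\rho\ge M\}}\rho\,|\dv u| .
\end{equation}
Now we let $M\to\infty$. The right hand side tends to zero because $\rho\dv u\in L^1(Q)$. Thus $\rho=0$ a.e.\ on $\{V>0\}$. As $V\le\rho$, this set has measure zero.
\end{proof}

\subsection{Estimate of the density up to the boundary}
Proposition \ref{P} requires $\rho\in L^2$ on the whole of $Q$. For $\gamma<2$ this does not follow from \eqref{bounds}. When $u_B=0$ it is obtained by testing the momentum equation with the Bogovskii operator, see \cite{FNP,NS}. When $u_B\cdot n\neq0$, the time derivative of that test function contains a term concentrated at $\Gamma$, which we have to estimate.

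\begin{prop}\label{P:press}
We have $\|\rho_k\|_{L^{\gamma+1/5}(Q)}\le C$. In particular $\rho_k$ is bounded in $L^2(Q)$, and $p_k(\rho_k)$ is bounded in $L^q(Q)$ with $q=1+1/(5\gamma)$.
\end{prop}
\begin{proof}
We omit the index $k$. All constants are independent of $\delta$ and $h$. We recall that $\rho$ is bounded in $L^\infty L^{9/5}$ and $u$ in $L^2L^6$.

{\bf Step I. Flux through the layer.} The function $g=\sqrt{1+\rho}$ is bounded in $L^\infty L^2$. It is transported with a source $S$ satisfying $|S|\le g|\dv u|$. We test its equation with $\psi(t)\eta_\delta\zeta$, where $\psi\in C_c^1(0,T)$, $0\le\psi\le1$ and $\|\psi'\|_{L^1}\le2$. This gives
$$
\int_Q\psi g\zeta\,u\cdot\nabla\eta_\delta=-\int_Q\eta_\delta\big[\psi'g\zeta+\psi g\,u\cdot\nabla\zeta+\psi S\zeta\big].
$$
The right hand side is bounded by \eqref{bounds}. We apply \eqref{layer} and \eqref{hardy} on the left and let $\psi\uparrow1$, obtaining
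\begin{equation}\label{flux}
\int_0^T\lay{\sqrt{1+\rho}\;\zeta^2}\,dt\le C .
\end{equation}

{\bf Step II. Time derivative.} Let $b=(1+\rho)^{1/5}$ and $G=\eta_\delta b$. Both are bounded in $L^\infty L^9$, and $b$ is transported with a source $S$ satisfying $|S|\le b|\dv u|$. For $\phi\in C^1(\overline\Omega)$, \eqref{layer} gives
$$
\frac d{dt}\int_\Omega G\phi=\int_\Omega G\,u\cdot\nabla\phi+\int_\Omega\big(\eta_\delta S+b\,w\cdot\nabla\eta_\delta\big)\phi+\lay{b\zeta\phi}.
$$
The first term is bounded by $\|b\|_{L^9}\|u\|_{L^6}\|\nabla\phi\|_{L^{18/13}}$. By Hardy's inequality the second is bounded by
$$
C\|b\|_{L^9}\big(\|\nabla u\|_{L^2}+\|\nabla w\|_{L^2}\big)\|\phi\|_{L^{18/7}},
$$
and $W^{1,18/13}\subset L^{18/7}$. For the third we note that $b^{12/5}\le\sqrt{1+\rho}$ and $|\zeta|^{12/5}\le C\zeta^2$. H\"older's inequality and \eqref{trace} then give
$$
|\lay{b\zeta\phi}|\le C\lay{\sqrt{1+\rho}\;\zeta^2}^{5/12}\,\|\phi\|_{W^{1,18/13}} .
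$$
By \eqref{flux}, the first factor is bounded in $L^{12/5}(0,T)\subset L^2(0,T)$. Altogether
\begin{equation}\label{Gt}
\|G\|_{L^\infty L^9}+\|\partial_tG\|_{L^2(0,T;(W^{1,18/13})^*)}\le C .
\end{equation}
For $h<\delta/4$ the mollification $G_h$ is compactly supported in $\Omega$. It also satisfies \eqref{Gt}, as one sees by extending $\phi$ to $\R^3$ and moving the mollifier onto it.

{\bf Step III. The test function.} Fix $\omega\in C_c^\infty(\Omega)$ with $\int_\Omega\omega=1$, take $\psi$ as in Step I, and set
$$
Y=\B\Big[G_h-\omega\int_\Omega G_h\Big],\qquad\varphi=\psi Y .
$$
By Fact \ref{F:bog}, $\varphi\in W^{1,2}_0(0,T;W^{2,9}_0(\Omega))$. Since $W^{2,9}_0\subset C^1(\overline\Omega)$, this function is admissible in \eqref{mom} by density. Fact \ref{F:bog} and \eqref{Gt} give
$$
\|Y\|_{L^\infty(Q)}+\|\nabla Y\|_{L^\infty L^9}+\|\partial_tY\|_{L^2L^{18/5}}\le C .
$$
From \eqref{mom} we get
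\begin{multline*}
\int_Q\psi\,p(\rho)G_h=\int_0^T\psi\Big(\int_\Omega G_h\Big)\Big(\int_\Omega p(\rho)\omega\Big)dt+\int_Q\psi\big[\St(\nabla u)-\rho u\otimes u\big]:\nabla Y\\
-\int_Q\rho u\cdot\big(\psi'Y+\psi\,\partial_tY\big).
\end{multline*}
By \eqref{bounds} we control
\begin{itemize}
\item $p(\rho)$ and $\rho u$ in $L^\infty L^1$, and $\nabla u$ in $L^2(Q)$;
\item $\rho u\otimes u$ in $L^1L^{9/8}$, since $\frac59+\frac13=\frac89$;
\item $\rho u$ in $L^2L^{18/13}$, since $\frac59+\frac16=\frac{13}{18}$.
\end{itemize}
So the right hand side is bounded. As $G_h\ge0$, (A1) implies $\int_Q\psi\rho^\gamma G_h\le C$. We conclude by Fatou's lemma, letting $h\to0$, $\delta\to0$ and $\psi\uparrow1$.
\end{proof}

\subsection{Estimate of the pressure term}
By Lemma \ref{L:en} and Proposition \ref{P:press} we may pass to a subsequence such that
\begin{equation}\label{weak}
\begin{array}{ll}
u_k\rightharpoonup u\ \mbox{ in }L^2W^{1,2},&\rho_k\rightharpoonup\rho\ \mbox{ in }L^{\gamma+1/5}(Q),\\[3pt]
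\sqrt{\rho_k}\rightharpoonup r\ \mbox{ in }L^4(Q),\qquad&\sqrt{\rho_k}\dv u_k\rightharpoonup m\ \mbox{ in }L^{4/3}(Q).
\end{array}
\end{equation}
We may also assume that $\sqrt{\rho_k}$ generates a Young measure $\sigma=\sigma_{t,x}$ on $[0,\infty)$. Then
$$
r=\int s\,d\sigma,\qquad\rho=\int s^2\,d\sigma,\qquad V=\rho-r^2=\int(s-r)^2\,d\sigma\ge0 .
$$

We use the weak continuity of the effective viscous flux, due to Lions \cite{Li}; see \cite[Chapter 6]{F04} or \cite[Chapter 7]{NS}. It is a local statement, and the form of the pressure plays no role in it.
\begin{fa}\label{F:flux}
Let $(\rho_k,u_k)$ satisfy \eqref{bounds} with $\gamma>3/2$. Suppose that they solve in $\mathcal D'(Q)$ the renormalized continuity equation, and the momentum equation with a function $\pi_k$ as the pressure. Suppose that $\pi_k$ is bounded in $L^q(Q)$ for some $q>1$. Let $b\in C^1([0,\infty))$ have compactly supported derivative. Then, along a subsequence,
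\begin{equation}\label{evf}
\nu\Big(\overline{b(\rho)\dv u}-\overline{b(\rho)}\,\dv u\Big)=\overline{\pi\,b(\rho)}-\overline\pi\;\overline{b(\rho)}\qquad\mbox{a.e.\ in }Q .
\end{equation}
\end{fa}

\begin{lem}\label{L:def}
The limits in \eqref{weak} satisfy hypothesis (c) of Proposition \ref{P}.
\end{lem}
\begin{proof}
For $R\ge0$ let $\ell(R)$ be the smallest nonnegative number such that
\begin{equation}\label{ell}
\frac{p(s^2)-p(s_0^2)}{s-s_0}\ge-\ell(R)\qquad\mbox{for all }0\le s_0\le R,\ s\ge0,\ s\ne s_0 .
\end{equation}
It is essential that $s$ is not restricted here. To see that $\ell(R)$ is finite, use (A1) to choose $R'>R$ with $p(s^2)\ge\max_{[0,R^2]}p$ for all $s\ge R'$. For such $s$ the quotient is nonnegative. For $s\le R'$ it is at least $-2R'\Lambda_{R'^2}$ by (A2). Clearly $\ell$ is nondecreasing.

We apply Fact \ref{F:flux} with $\pi_k=p_k(\rho_k)$. By local uniform convergence of $p_k$, (A1) and Proposition \ref{P:press}, we have $p_k(\rho_k)-p(\rho_k)\to0$ in $L^1(Q)$. Hence $\overline\pi$ and $\overline{\pi\,b(\rho)}$ are the integrals of $p(s^2)$ and $p(s^2)b(s^2)$ against $\sigma$.

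The functions $b_j(z)=\min\{\sqrt z,j\}$, $j\in\mathbb N$, are uniform limits of functions admitted in Fact \ref{F:flux}. After a diagonal extraction, \eqref{evf} therefore holds for every $b_j$. Put
$$
r_j=\overline{b_j(\rho)}=\int\min\{s,j\}\,d\sigma,\qquad m_j=\overline{b_j(\rho)\dv u}.
$$
The function $\min\{s,j\}-r_j$ has mean zero with respect to $\sigma$. So \eqref{evf} can be written as
$$
\nu\,(m_j-r_j\dv u)=\int\big(\min\{s,j\}-r_j\big)\big(p(s^2)-p(r_j^2)\big)\,d\sigma .
$$
Since $r_j\le j$, we have
$$
0\le\big(\min\{s,j\}-r_j\big)(s-r_j)\le(s-r_j)^2 .
$$
Since also $r_j\le r$, inequality \eqref{ell} with $s_0=r_j$ gives
\begin{equation}\label{mj}
\nu\,(m_j-r_j\dv u)\ge-\ell(r)\int(s-r_j)^2\,d\sigma=-\ell(r)\big(V+(r-r_j)^2\big).
\end{equation}
As $j\to\infty$, $r_j\to r$ a.e. Moreover $|\sqrt z-b_j(z)|\le z/j$, so
$$
\|m_j-m\|_{L^1(Q)}\le j^{-1}\sup_k\|\rho_k\|_{L^2(Q)}\|\dv u_k\|_{L^2(Q)}\to0 .
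$$
Passing to the limit a.e.\ in \eqref{mj} along a subsequence, we obtain (c) with $L=\ell/\nu$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}
\begin{proof}[Proof of Theorem \ref{T2}]
We work with the subsequence chosen in Section 2.4.

{\bf Step I. Products.} By \eqref{bounds}, the sequences $\rho_k$, $\sqrt{\rho_k}$ and $\rho_ku_k$ are bounded in $L^\infty L^{9/5}$, $L^\infty L^{18/5}$ and $L^\infty L^{9/7}$ respectively. By their equations, their integrals against a fixed function from $C_c^\infty(\Omega)$ are equicontinuous in time. So each of them converges in the corresponding space $C_wL^q$.

All three exponents exceed $6/5$, hence $L^q(\Omega)$ is compactly embedded in $W^{-1,2}(\Omega)$, and the convergence is strong in $L^2W^{-1,2}$. Since $w_k\rightharpoonup w$ in $L^2W^{1,2}_0$, we can identify the limits of the products:
\begin{equation}\label{prod}
\rho_ku_k\rightharpoonup\rho u,\qquad\sqrt{\rho_k}\,u_k\rightharpoonup ru,\qquad\rho_ku_k\otimes u_k\rightharpoonup\rho u\otimes u .
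\end{equation}
These limits hold weakly in $L^1(Q)$, because the three sequences are bounded in $L^2L^{18/17}$.

{\bf Step II. Strong convergence of the density.} We pass to the limit in Definition \ref{D}(i) with $b(z)=z$ and $b(z)=\sqrt z$. For the latter the source is $\frac12\sqrt{\rho_k}\dv u_k$. By \eqref{weak}, \eqref{prod} and the convergence of the data, we obtain hypotheses (a) and (b) of Proposition \ref{P}. Hypothesis (c) is Lemma \ref{L:def}, and $\rho\in L^2(Q)$ by Proposition \ref{P:press}.

Hence $\rho=r^2$. It follows that
$$
\|\sqrt{\rho_k}\|_{L^2(Q)}^2=\int_Q\rho_k\to\int_Q\rho=\|r\|_{L^2(Q)}^2,
$$
so $\sqrt{\rho_k}\to r$ strongly in $L^2(Q)$. By Proposition \ref{P:press}, $\rho_k\to\rho$ strongly in $L^\gamma(Q)$.

{\bf Step III. The limit is a weak solution.} From the definition of the potentials,
$$
|H_k(z)-H(z)|\le|z-1|\sup_{[0,\max\{z,1\}]}|p_k-p| .
$$
So $H_k\to H$ locally uniformly, and by \eqref{Hk} the infima of $H_k$ converge to $\underline H$. By (A1), \eqref{Hk} and Vitali's theorem,
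$$
p_k(\rho_k)\to p(\rho),\qquad H_k(\rho_k)\to H(\rho)\qquad\mbox{in }L^1(Q).
$$
In the same way $H_k(\rho_{0,k})\to H(\rho_0)$ in $L^1(\Omega)$ and $H_k(\rho_{B,k})\to H(\rho_B)$ in $L^1(\Gamma)$.

Together with \eqref{prod} this gives \eqref{mom}. If $b'$ has compact support, then $b(\rho_k)$ and $\rho_kb'(\rho_k)$ converge strongly in $L^2(Q)$, which gives Definition \ref{D}(i).

Finally, we multiply \eqref{en} by a nonnegative $\psi\in C_c(0,T)$ and integrate in $\tau$. The term containing $\St(\nabla w_k):\nabla w_k$ is weakly lower semicontinuous. All the other terms converge, by \eqref{prod} and the limits just listed. As $\psi$ is arbitrary, \eqref{en} holds for $(\rho,u)$ and a.e.\ $\tau$. The bounds required in Definition \ref{D} are inherited from \eqref{bounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $p$ is continuous and $p(0)=0$, there are $q_k\in C^\infty([0,\infty))$ with $q_k(z)=z$ near $z=0$ and $|q_k-p|\le1/k$ on $[0,2k]$. We put
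$$
p_k(z)=\chi(z/k)\,q_k(z)+\big(1-\chi(z/k)\big)z^\gamma .
$$
These functions satisfy the assumptions of Fact \ref{F:cjn}. They satisfy (A1) with $a+1$ in place of $a$, and they converge to $p$ locally uniformly.

Let $\rho_{0,k}=\rho_0+1/k$ and $u_{0,k}=\sqrt{\rho_0}\,u_0/\sqrt{\rho_{0,k}}$. Let $\rho_{B,k}$ be positive continuous functions converging to $\rho_B$ in $L^\gamma(\Gamma)$. Fact \ref{F:cjn} provides weak solutions $(\rho_k,u_k)$ for these pressures and data, all with the same extension $U$. Theorem \ref{T2} applies to this sequence, and its limit is the required solution.
\end{proof}

\section{Concluding remarks}
In the range of exponents of Lions' theorem, monotonicity of the pressure can thus be replaced by the local condition (A2). The boundary enters only through Lemma \ref{L:bd} and Steps I and II of Proposition \ref{P:press}. On the torus, with positive total mass, these terms are absent and $\nabla\Delta^{-1}$ replaces $\B$. The same proof then gives the periodic version of Theorem \ref{T2} without condition \eqref{BJ}.

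Our argument has two limitations. First, it is qualitative. It shows that the two-point functional \eqref{twopoint} tends to zero with $h$ uniformly along the sequence, but it gives no rate. Under the stronger assumption \eqref{BJ}, an explicit logarithmic rate is obtained on the torus in \cite{BJ}.

Second, we do not reach the range $3/2<\gamma<9/5$, where existence is known for eventually monotone pressures \cite{F02,CJN}. In that range the density is not known to be square integrable, and we cannot show that the right hand side of \eqref{mass} tends to zero. Whether Theorem \ref{T1} holds for such $\gamma$ remains open.

\end{document}
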